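\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\CH}{\mathbb{CH}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Volume entropy and Cheeger constant of K\"ahler manifolds]{Volume entropy and Cheeger constant of K\"ahler manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a complete K\"ahler manifold of complex dimension $m$ with $\Ric_g\ge -2(m+1)g$. We prove that the Bishop--Gromov inequality holds with complex hyperbolic space as the model, up to a factor depending only on $m$. In particular, the volume entropy is at most $2m$. For the universal cover of a compact manifold, we show that equality forces the Cheeger constant to be $2m$, and hence occurs only for ball quotients. This extends a theorem of Ledrappier--Wang from bisectional curvature to Ricci curvature. As applications, we obtain the sharp upper bound for the first $p$-Dirichlet eigenvalue for every $p>1$, and a sharp bound for the minimal entropy of compact K\"ahler manifolds with nef canonical bundle.
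\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g,J)$ be a complete, connected K\"ahler manifold of complex dimension $m\ge2$. We write $B(o,R)$ for the geodesic ball with center $o$ and radius $R$, and $V(o,R)$ for its volume. The volume entropy of $(M,g)$ is
\[
h(M,g)=\limsup_{R\to\infty}\frac{\log V(o,R)}{R},
\]
a number which does not depend on $o$. Our standing curvature assumption is
\begin{equation}\label{Ricci}
\Ric_g+2(m+1)g\ge0.
\end{equation}
The model is complex hyperbolic space $\CH^m$, with sectional curvatures in $[-4,-1]$. It satisfies \eqref{Ricci} with equality, and its balls have volume $\frac{\pi^m}{m!}\sinh^{2m}R$. Thus $h(\CH^m)=2m$.

Under \eqref{Ricci}, Bishop's theorem gives $h\le\sqrt{4m^2+2m-2}$. This is the entropy of a real hyperbolic space, which is not K\"ahler. When the bisectional curvature is bounded below by that of $\CH^m$, Li--Wang \cite{LiWang} proved a sharp Laplacian comparison theorem, and with it $h\le 2m$. Under the same hypothesis, Ledrappier--Wang \cite{LedrappierWang} showed that the universal cover of a compact manifold has $h=2m$ only if it is $\CH^m$. These works left the following questions open:
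\begin{enumerate}
\item Does the Ricci bound \eqref{Ricci} alone imply $h\le 2m$?
\item If so, does equality characterize $\CH^m$ among universal covers of compact manifolds?
\end{enumerate}
The classical argument is not available, since Liu \cite{LiuLocal} showed that pointwise Laplacian comparison with complex space forms fails under a Ricci bound.

The main evidence has come from the spectrum. Munteanu \cite{Munteanu1} proved that \eqref{Ricci} implies that the bottom of the spectrum is at most $m^2$, and he characterized equality for universal covers in \cite{Munteanu2}. Munteanu--Wang \cite{MunteanuWang} extended the estimate to the $p$-Laplacian for a bounded range of $p$ depending on $m$. Liu \cite{LiuRicci} obtained non-sharp improvements of the Riemannian comparison theorems. We refer to \cite{ChoChoi} for a recent survey of the spectral results. To the best of our knowledge, questions (1) and (2) had not been answered. We answer both affirmatively.

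\subsection{Discussion of Main Results}

Our first result controls the volume at every scale.

\begin{theorem}\label{VolumeComparison}
There is a constant $C(m)$ such that every complete K\"ahler manifold $(M,g)$ of complex dimension $m$ satisfying \eqref{Ricci} obeys
\[
\frac{V(o,R)}{V(o,R')}\le C(m)\,\frac{\sinh^{2m}R}{\sinh^{2m}R'}
\]
for all $o\in M$ and $0<R'\le R$. In particular, $h(M,g)\le 2m$.
\end{theorem}

The rate of growth is optimal, as $\CH^m$ shows. We do not determine the best value of $C(m)$.

For the case of equality, recall that the Cheeger constant of a complete noncompact manifold is
\[
\Ch(M,g)=\inf_\Omega\frac{A(\partial\Omega)}{V(\Omega)},
\]
where $\Omega$ ranges over bounded smooth domains, and $A$ and $V$ denote area and volume.

\begin{theorem}\label{Rigidity}
Let $(M,g)$ be the universal cover of a compact K\"ahler manifold of complex dimension $m$ satisfying \eqref{Ricci}. If $h(M,g)=2m$, then $\Ch(M,g)=2m$ and $(M,g)$ is isometric to $\CH^m$.
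\end{theorem}

\subsubsection{Applications}
For $1<p<\infty$, let $\lambda_{1,p}(M)$ be the infimum of the quotient $\int|\nabla f|^p/\int|f|^p$ over nonzero $f\in C_c^\infty(M)$. The next statement removes the restriction on $p$ in \cite{MunteanuWang}.

\begin{corollary}\label{Eigenvalues}
If $(M,g)$ is a complete K\"ahler manifold satisfying \eqref{Ricci}, then
\[
\lambda_{1,p}(M)\le\left(\frac{2m}{p}\right)^p\qquad\text{for all }1<p<\infty.
\]
If $M$ is the universal cover of a compact K\"ahler manifold and equality holds for one value of $p$, then $M$ is isometric to $\CH^m$.
\end{corollary}

We also obtain an inequality between a smooth invariant and a Chern number.

\begin{corollary}\label{MinimalEntropy}
Let $N$ be a compact K\"ahler manifold of complex dimension $m$ whose canonical bundle $K_N$ is nef, and let $\widetilde N$ be its universal cover. Then
\[
\inf_g\; h(\widetilde N,g)^{2m}\,V(N,g)\le\frac1{m!}\left(\frac{4\pi m^2}{m+1}\right)^m\int_Nc_1(K_N)^m,
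\]
where the infimum is over all Riemannian metrics on $N$.
\end{corollary}

By the theorem of Besson--Courtois--Gallot \cite{BCG}, the infimum on a compact ball quotient is attained by the locally symmetric metric. Hence equality holds for these manifolds.

\subsubsection{Eigenfunctions with a gradient estimate}
Our construction resembles, and the Cheeger bound in Section \ref{Cheeger} follows, the way in which P\'erez-Ayala--Tyrrell \cite{PT} compute Cheeger constants of submanifolds of asymptotically hyperbolic spaces, following Lee \cite{Lee} and Hijazi--Montiel--Raulot \cite{HMR}. They take a positive solution of $\Delta u=\text{const}\cdot u$ for which $|\nabla\log u|$ satisfies the sharp bound of the model space. They then apply the divergence theorem to $\nabla\log u$. The only loss is a partial trace of the trace-free Hessian of $u$. In effect, $\log u$ serves as a distance function without a cut locus.

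In our setting no sharp pointwise gradient estimate is known, so we build it into the equation. We construct a function $u=e^{-2mv}$ which solves $\Delta u=\frac{2m}{m+1}u$ wherever $|\nabla u|\le 2mu$, and we penalize any violation of this bound. The error term is again a partial trace of the Hessian, now over the complex directions tangent to the level sets. The K\"ahler condition expresses it through a divergence. We therefore correct $\nabla v$ to a vector field whose weighted divergence has a sign, up to an arbitrarily small error (Proposition \ref{DivergenceInequality}).

Several ingredients are taken from earlier work. The combination of the Bochner formula with the divergence identity for the complex Hessian is due to Munteanu \cite{Munteanu1}, and powers of the gradient appear as weights in \cite{MunteanuWang}. Penalization of a gradient constraint goes back to Evans \cite{Evans}. Deducing rigidity from a distance-like function with almost constant Laplacian is the strategy of \cite{LedrappierWang,LiuShort}. The new points are the choice of equation \eqref{Equation} and of the vector field \eqref{Z}.

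\subsection{Organization of the Paper}
Section \ref{Preliminaries} fixes notation and records three divergence formulas. In Section \ref{Eigenfunctions} we construct $v$. Section \ref{Divergence} contains the main pointwise inequality, which we integrate in Section \ref{Growth} to prove Theorem \ref{VolumeComparison}. In Section \ref{Cheeger} we prove Theorem \ref{Rigidity} and the two corollaries.

\section{Preliminaries}\label{Preliminaries}

From now on $(M,g,J)$ is complete and satisfies \eqref{Ricci}. We fix $o\in M$ and put
\[
r=d(o,\cdot),\qquad n=m-1,\qquad \theta=\frac1{2(m+1)}\le\frac16.
\]
Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $m$.

\begin{lemma}\label{SmoothDistance}
There is a smooth function $\rho$ on $M$ such that $|\rho-r|\le2$ and $|\nabla\rho|+|\Delta\rho|\le C$.
\end{lemma}

\begin{proof}
Let $\{q_i\}$ be a maximal $1$-separated set. By \cite[Theorem 6.33]{CheegerColding}, there are smooth functions $\phi_i:M\to[0,1]$, equal to $1$ on $B(q_i,1)$ and supported in $B(q_i,2)$, with $|\nabla\phi_i|+|\Delta\phi_i|\le C$. By the Riemannian Bishop--Gromov inequality, each point lies in at most $C$ of the supports. Take $\rho=\sum r(q_i)\phi_i/\sum\phi_i$.
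\end{proof}

Given a parameter $s\ge m$, we study the equation
\begin{equation}\label{Equation}
\tfrac12\Delta v=mP+x,\qquad\text{where}\quad P=|\nabla v|^2,\quad x=-\theta+s\,(P-1)_+.
\end{equation}
Equivalently, $u=e^{-2mv}$ satisfies $\Delta u=-4mxu$. We write $x'=dx/dP$, so that $x'=0$ for $P<1$ and $x'=s$ for $P>1$.

Our solutions lie in $W^{3,q}_{\mathrm{loc}}$ for all $q<\infty$, and formulas involving third derivatives hold almost everywhere. Since $\nabla P=0$ almost everywhere on $\{P=1\}$, derivatives with respect to $P$ may be taken from the left on that set.

Let $S=\nabla^2v$, viewed also as an endomorphism, and let $E=\frac12\big(S+S(J\cdot,J\cdot)\big)$ be its $J$-invariant part. Set $F=\frac12\Delta v=\frac12\operatorname{tr}E$ and
\[
X_1=F\nabla v-E\nabla v,\qquad X_2=S\nabla v=\tfrac12\nabla P.
\]
We use the weighted divergence
\[
\D X=\tfrac12e^{2mv}\Div(e^{-2mv}X)=\tfrac12\Div X-m\ip{X}{\nabla v}.
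\]
For a continuous, piecewise smooth function $\phi$, it satisfies
\begin{equation}\label{Product}
\D\big(\phi(P)X\big)=\phi(P)\D X+\phi'(P)\ip{X_2}{X}.
\end{equation}

At a point where $P>0$, put $\nu=\nabla v/\sqrt P$ and $\mathcal H=\{\nu,J\nu\}^\perp$. Define
\[
z=S(\nu,\nu),\qquad\alpha=E(\nu,\nu),\qquad y=P+x-\alpha,
\]
so that $F-\alpha=nP+y$. Let $\xi$ and $\eta$ be the $\mathcal H$-components of $E\nu$ and $S\nu$, respectively. Since $E(\nu,J\nu)=0$, we have
\begin{equation}\label{InnerProducts}
\begin{aligned}
\ip{X_1}{\nabla v}&=P(nP+y),&\qquad\ip{X_1}{X_2}&=P\big(z(nP+y)-\ip{\xi}{\eta}\big),\\
\ip{X_2}{\nabla v}&=Pz,&|X_2|^2&\ge P\big(z^2+|\eta|^2\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{ThreeFormulas}
We have $\D(\nabla v)=x$. Moreover, almost everywhere on $\{P>0\}$,
\begin{align}
\D X_1&\le(nP+y)\left(2x-\frac mny\right)-2|\xi|^2,\label{DX1}\\
\D X_2&\ge(m+1)P(P-1)+2P(2x-y)+2(x-y)^2+\frac{y^2}{n}\label{DX2}\\
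&\qquad+z^2-2\alpha z+(m+2x')Pz+2|\xi|^2+2|\eta-\xi|^2.\notag
\end{align}
\end{lemma}

\begin{proof}
The first formula is \eqref{Equation}. The endomorphism $E$ commutes with $J$, and its trace over the $2n$-dimensional space $\mathcal H$ is $2(nP+y)$. The endomorphism $S-E$ anticommutes with $J$ and is orthogonal to $E$. Writing both in a frame adapted to $\nu$, $J\nu$ and $\mathcal H$, we find
\begin{equation}\label{Norms}
\tfrac12|E|^2\ge\alpha^2+2|\xi|^2+\frac{(nP+y)^2}{n},\qquad
\tfrac12|S-E|^2\ge(z-\alpha)^2+2|\eta-\xi|^2.
\end{equation}

On a K\"ahler manifold $v_{i\bar j,\bar l}=v_{i\bar l,\bar j}$, because $\partial\bar\partial v$ is closed. Taking a trace gives $\Div E=dF$. Hence $\Div X_1=\ip{Fg-E}{S}=2F^2-|E|^2$, and
\[
\D X_1\le F^2-\alpha^2-\frac{(nP+y)^2}{n}-mP(nP+y)-2|\xi|^2.
\]
Since $F^2-\alpha^2=(nP+y)(2F-nP-y)$ and $F=mP+x$, this is \eqref{DX1}.

Next, $\ip{\nabla\Delta v}{\nabla v}=4(m+x')Pz$. The Bochner formula and \eqref{Ricci} then give
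\[
\D X_2\ge\tfrac12|S|^2-(m+1)P+(m+2x')Pz.
\]
Inequality \eqref{DX2} follows from \eqref{Norms} and the identity
\[
2\alpha^2+\frac{(nP+y)^2}{n}=(m+1)P^2+2P(2x-y)+2(x-y)^2+\frac{y^2}n.\qedhere
\]
\end{proof}

\section{Eigenfunctions with a Prescribed Gradient Estimate}\label{Eigenfunctions}

We now solve \eqref{Equation} outside a ball, with bounds that are independent of $s$.

\begin{proposition}\label{Existence}
There is $R_0=R_0(m)$ with the following property. For every $s\ge m$, equation \eqref{Equation} has a solution $v$ on $\{r>R_0\}$, of class $W^{3,q}_{\mathrm{loc}}$ for all $q<\infty$, such that
\begin{equation}\label{Bounds}
-\theta\le x\le\frac12,\qquad P\le1+\frac1s,\qquad cr\le v\le\left(1+\frac1s\right)r+C.
\end{equation}
\end{proposition}

\begin{proof}
Choose regular values $b_0\in[3,4]$ and $b_j\to\infty$ of $\rho$, and let $U_j=\{b_0<\rho<b_j\}$. This is a bounded smooth open set on which $r\ge1$, and each of its components has nonempty boundary.

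For small $c$, the function $\underline v=c\rho$ satisfies $|\nabla\underline v|\le1$ and $\frac12\Delta\underline v\ge m|\nabla\underline v|^2-\theta$. It is therefore a subsolution of \eqref{Equation}. The solution $\overline v$ of $\frac12\Delta\overline v=-\theta$ in $U_j$ with $\overline v=\underline v$ on $\partial U_j$ is a supersolution, and $\overline v\ge\underline v$ by the maximum principle. The right side of \eqref{Equation} is a locally Lipschitz function of $\nabla v$ with quadratic growth. Thus the method of sub- and supersolutions (see \cite{AmannCrandall}) gives a solution $v_j\in C^2(\overline{U_j})$ with $\underline v\le v_j\le\overline v$.

We claim that $v_j\le Kr$ for some $K=K(m)$. For large $K$ this holds on $\partial U_j$. At an interior maximum of $v_j-Kr$, Calabi's trick and the Riemannian Laplacian comparison theorem give $|\nabla v_j|=K$ and $\Delta v_j\le CK$. The equation gives $\Delta v_j\ge2mK^2-2\theta$ at the same point, which is impossible for large $K$. This proves the claim.

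Next we bound $x$ for the solution $v_j$, by the method of Cheng--Yau \cite{ChengYau}. On the open set $\{x>\frac12\}$ the function $v_j$ is smooth, $1<P\le Cx$, and
\[
\frac{F^2}{m}-(m+1)P=mP(P-1)+(2x-1)P+\frac{x^2}m\ge\frac{x^2}{m}.
\]
We insert this, together with $|S|^2\ge2F^2/m$ and $\nabla x=s\nabla P$, into the Bochner formula. As $s\ge m$, we get
\begin{equation}\label{Bernstein}
\frac2mx^2\le\frac1{2s}\Delta x+4\sqrt P\,|\nabla x|.
\end{equation}
For $L\ge1$, take a smooth function $\psi$ of $\rho$ with values in $[0,1]$ and compact support in $U_j$. We choose it equal to $1$ on $\{b_0+L\le\rho\le b_j-L\}$, with $|\nabla\psi|+|\Delta\psi|\le C/L$. Suppose that $G=\max\psi^2x$ exceeds $\frac12$. At a maximum point,
\[
\nabla x=-\frac{2x\nabla\psi}{\psi},\qquad\Delta x\le x\left(\frac{6|\nabla\psi|^2}{\psi^2}-\frac{2\Delta\psi}{\psi}\right).
\]
Multiplying \eqref{Bernstein} by $\psi^2/x$ gives $G\le CL^{-1}(1+\sqrt G)$. This is a contradiction once $L=L(m)$ is large. Hence $x\le\frac12$, and so $P\le1+\frac1s$, on $\{b_0+L\le\rho\le b_j-L\}$.

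Set $R_0=L+6$. On compact subsets of $\{r>R_0\}$, the functions $v_j$, their gradients and their Laplacians are uniformly bounded for large $j$. A subsequence therefore converges in $C^1_{\mathrm{loc}}$, and weakly in $W^{2,q}_{\mathrm{loc}}$, to a solution $v$. The right side of \eqref{Equation} is then in $W^{1,q}_{\mathrm{loc}}$, so $v\in W^{3,q}_{\mathrm{loc}}$. We have $c\rho\le v\le Kr$. The upper bound for $v$ in \eqref{Bounds} follows by integrating $|\nabla v|\le1+\frac1s$ along minimizing geodesics from $o$, starting at radius $R_0+1$.
\end{proof}

\section{A Divergence Inequality on K\"ahler Manifolds with $\Ric_g+2(m+1)g\ge0$}\label{Divergence}

Let $v$ be given by Proposition \ref{Existence}. Introduce the polynomial
\[
\Phi(x)=2+mx+(m+1)x^2,
\]
which satisfies $\Phi(-\theta)=\frac32+\frac32\theta$ and $\Phi'(-\theta)=n$. We also need the constants
\[
k=n(2m+1),\qquad\lambda=n-\frac{n}{2(2m-1)},\qquad\kappa=\frac{4m+1}{2m+1}\,\theta,\qquad a=\frac32+\lambda-\kappa.
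\]
They are chosen so that
\begin{equation}\label{Constants1}
k+1=m(2m-1),\quad k-n=2nm,\quad(k+1)(n-\lambda)=\frac{nm}2,\quad k\kappa-n\theta=4nm\theta.
\end{equation}
Moreover $n-\frac14\le\lambda\le n$ and $0\le2\theta-\kappa\le\frac\theta5$. Since $m\ge2$, it follows that
\begin{equation}\label{Constants2}
a\ge m+\frac14-2\theta\ge m-\frac1{12}\ge\frac{(m+1)^2}{2m+1},\qquad\text{and so}\qquad k\theta a\ge\frac{n(m+1)}2.
\end{equation}
Define
\begin{equation}\label{Z}
Z=\begin{cases}
X_1-\frac12\Phi'(x)X_2+\Phi(x)\nabla v&\text{if }P\ge1,\\[4pt]
P^k\left(X_1-\frac n2X_2+(\kappa-\lambda P)\nabla v\right)+\left(a+\frac32\theta\right)\nabla v&\text{if }P\le1.
\end{cases}
\end{equation}
The coefficients of $X_1$, $X_2$ and $\nabla v$ agree at $P=1$, so $Z\in W^{1,q}_{\mathrm{loc}}$. By \eqref{Bounds}, we have $|Z|\le C(1+|S|)$.

\begin{remark}
In the formal limit $s\to\infty$, the level sets of $v$ in the first region are equidistant. Their mean curvature is $2(m+x)$, and the trace of their second fundamental form over $\mathcal H$ is $2(n+y)$. For a horosphere in $\CH^m$ we have $x=y=0$. The first two coefficients of $\Phi$ make the terms of $\D Z$ that are linear in $(x,y)$ cancel, and the third gives the quadratic terms a sign. The second region takes the place of the cut locus.
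\end{remark}

\begin{proposition}\label{DivergenceInequality}
There are constants $s_0$ and $C_1$, depending only on $m$, such that if $s\ge s_0$, then at almost every point and for all $\eps\ge0$,
\begin{equation}\label{Main}
\D Z-\eps\ip{Z}{\nabla v}\le-\frac12x^2-\eps(2-\eps)P+\frac{C_1}{s}.
\end{equation}
\end{proposition}

We treat the two regions separately. In both we write $t=y-2x$.

\begin{proof}[Proof of Proposition \ref{DivergenceInequality} on $\{P>1\}$]
Here $x'=s$. Put $\mu=1+2(m+1)x$, so that $\Phi'=n+\mu$. By \eqref{Bounds}, $0\le\mu\le m+2$. From \eqref{Product} and \eqref{InnerProducts},
\[
\D Z=\D X_1-\tfrac12\Phi'\D X_2-(m+1)s|X_2|^2+x\Phi+s\Phi'Pz.
\]
We apply Lemma \ref{ThreeFormulas}. The term $s\Phi'Pz$ cancels against the term containing $x'$ in \eqref{DX2}. After discarding some nonpositive terms, we are left with
\[
\begin{split}
\D Z\le{}&(nP+y)\left(2x-\frac mny\right)+x\Phi-\Phi'\left(P(2x-y)+(x-y)^2+\frac{y^2}{2n}\right)\\
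&+\Phi'z\left(\alpha-\frac m2P\right)-(m+1)sz^2.
\end{split}
\]
As $|\alpha|\le C(1+|t|)$, the second line is at most $-sz^2+C(1+t^2)/s$. Replacing $P$ by $1$ in the first line costs at most $C(1+t^2)/s$. Expanding, we obtain
\begin{equation}\label{Upper1}
\D Z\le Q-sz^2+\frac{C(1+t^2)}{s},
\end{equation}
where
\[
Q=-\left(\frac mn+\Phi'+\frac{\Phi'}{2n}\right)y^2+4(m+1)x(1+x)y-(m+1)x^2(4+x).
\]
The factor in the first parentheses is at least $m+\frac12+\mu$. Using this bound and then substituting $y=2x+t$, we find
\[
-Q\ge\left(m+\frac12+\mu\right)t^2+2\mu xt+\frac{3+\mu}{2}x^2.
\]
Now regard $\mu$ as an independent parameter. The quadratic form
\[
\left(m-\frac12+\mu\right)t^2+2\mu xt+\frac{2+\mu}2x^2
\]
is nonnegative for $\mu=0$. It is also nonnegative for $\mu=m+2$, because $(2m+\frac32)(m+4)\ge2(m+2)^2$ when $m\ge2$. Being affine in $\mu$, it is nonnegative on the whole interval. Thus $Q\le-t^2-\frac12x^2$, and for large $s$ inequality \eqref{Upper1} becomes
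\begin{equation}\label{Upper2}
\D Z\le-\tfrac12x^2-\tfrac12t^2-sz^2+\frac Cs.
\end{equation}

On the other hand, $\Phi$ is increasing on $[-\theta,\infty)$, so $nP+2x+\Phi\ge m+\frac12-\frac\theta2\ge2$. Therefore
\[
\ip Z{\nabla v}=P\left(nP+2x+\Phi+t-\tfrac12\Phi'z\right)\ge2P-P|t|-C|z|,
\]
and
\[
-\eps\ip Z{\nabla v}\le-2\eps P+\tfrac12t^2+sz^2+\eps^2\left(\frac{P^2}2+\frac Cs\right).
\]
For large $s$ we have $\frac12P^2+C/s\le P$. Adding \eqref{Upper2} gives \eqref{Main}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{DivergenceInequality} on $\{P\le1\}$]
Here $x=-\theta$ and $x'=0$. Where $P=0$ we have $\D Z=-\theta(a+\frac32\theta)$, and \eqref{Main} is clear. Assume $P>0$, and put $Y=X_1-\frac n2X_2+(\kappa-\lambda P)\nabla v$. By \eqref{Product},
\begin{equation}\label{Lower1}
\D Z=P^kI-\theta a-\tfrac32\theta^2,
\end{equation}
where
\[
I=\D X_1-\frac n2\D X_2+\theta(\lambda P-\kappa)-\lambda Pz+\frac kP\ip{X_2}{Y}.
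\]
We estimate $I$ with Lemma \ref{ThreeFormulas} and \eqref{InnerProducts}. Grouping the terms that contain $\xi$ or $\eta$, those that contain $z$, and the rest, we get $I\le I_1+I_2+I_3$, with
\begin{align*}
I_1&=-2m|\xi|^2-(k-2n)\ip\xi\eta-\frac n2(k+2)|\eta|^2,\\
I_2&=-\frac n2(k+1)z^2+z\left[\left((k+1)(n-\lambda)-\frac{nm}2\right)P+(k-n)y+k\kappa-n\theta\right],\\
I_3&=\frac{n(m+1)}2P(1-P)-(P+2m\theta)y-\left(\frac mn+n+\frac12\right)y^2-n\theta^2+\theta(\lambda P-\kappa).
\end{align*}

First, $I_1\le0$, because $(k-2n)^2=n^2(2m-1)^2\le4mn(k+2)$.

Second, let $\tilde z=z-\frac{2t}{2m-1}$. Since $t=y+2\theta$, the identities \eqref{Constants1} give
\[
I_2=2nm\,tz-\frac{nm(2m-1)}2z^2=\frac{2nm}{2m-1}t^2-\frac{nm(2m-1)}2\tilde z^2\le\left(m-\frac12\right)t^2-\frac{n^2}2\tilde z^2.
\]

Third, we have $\frac mn+n+\frac12\ge m+\frac12$ and $1+2m\theta=4\theta(m+\frac12)$. Completing the square,
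\[
-(1+2m\theta)y-\left(m+\frac12\right)y^2-n\theta^2=-\left(m+\frac12\right)t^2+\frac32\theta.
\]
Also $(1-P)y\le(1-P)t\le\frac12(1-P)^2+\frac12t^2$ and $\lambda P\le\lambda$. Hence
\[
I_3\le\theta a+\frac{n(m+1)}2P(1-P)+\frac12(1-P)^2-mt^2\le\theta a+\frac{n(m+1)}2(1-P)-mt^2.
\]

Adding the three estimates and using \eqref{Constants2}, we arrive at
\[
I\le\theta a\big(1+k(1-P)\big)-\tfrac12\big(t^2+n^2\tilde z^2\big).
\]
Since $P^k(1+k(1-P))\le1$ on $[0,1]$, formula \eqref{Lower1} yields
\begin{equation}\label{Lower2}
\D Z\le-\tfrac32x^2-\tfrac12P^k\big(t^2+n^2\tilde z^2\big).
\end{equation}

It remains to estimate the flux. By \eqref{InnerProducts},
\[
\ip Z{\nabla v}=\left(a+\frac32\theta\right)P+P^{k+1}\left((n-\lambda)P+\kappa-2\theta+\frac{m}{2m-1}t-\frac n2\tilde z\right).
\]
We have $a+\frac32\theta-\frac\theta5\ge m\ge2$ by \eqref{Constants2}, so the right side is at least $2P-P^{k+1}(|t|+n|\tilde z|)$. Consequently,
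\[
-\eps\ip Z{\nabla v}\le-2\eps P+\tfrac12P^k\big(t^2+n^2\tilde z^2\big)+\eps^2P^{k+2}.
\]
As $P^{k+2}\le P$, adding \eqref{Lower2} gives \eqref{Main}.
\end{proof}

\section{Volume Growth: Proof of Theorem \ref{VolumeComparison}}\label{Growth}

We enlarge $s_0$ so that $C_1/s_0\le\theta^2/8$, and we set $R_1=R_0+2$.

\begin{proposition}\label{IntegralEstimate}
Let $s\ge s_0$, and let $v$ be the solution in Proposition \ref{Existence}. Then
\begin{equation}\label{VolumeBound}
V(o,s)\le Ce^{2ms}\,V(o,1)
\end{equation}
and
\begin{equation}\label{DefectBound}
\int_{\{R_1<r<s\}}e^{-2mr}x^2\le C\,V(o,1).
\end{equation}
\end{proposition}

\begin{proof}
Let $\zeta=\min\{1,(r-R_0-1)_+\}$. By \eqref{Bounds}, both $|\nabla v|$ and $|\Delta v|$ are at most $C$. Integrate the Bochner formula against the square of a cutoff supported in $\{R_0<r<R_0+3\}$, and integrate the term $\ip{\nabla\Delta v}{\nabla v}$ by parts. This bounds the integral of $|S|^2$ over the support of $\nabla\zeta$ by $CV(o,R_0+3)\le CV(o,1)$. Hence
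\begin{equation}\label{InnerFlux}
\int|\nabla\zeta|\,|Z|\le C\,V(o,1).
\end{equation}

Let $\chi:[0,\infty)\to[0,1]$ be continuous, piecewise smooth, nonincreasing and compactly supported. Since $v\ge cr$, the function $\zeta\chi(v)$ has compact support. We have $x-P\le-\theta$ everywhere, and so
\[
\tfrac12\Div\big(\chi(v)e^{-2(m+1)v}\nabla v\big)\le-\theta\,\chi(v)e^{-2(m+1)v}.
\]
Integrating against $\zeta$ and letting $\chi$ increase to $1$, we obtain
\begin{equation}\label{APriori}
\int\zeta e^{-2(m+1)v}<\infty.
\end{equation}

Where $\chi(v)>0$ we have
\[
\tfrac12\Div\big(e^{-2mv}\chi(v)^2Z\big)=e^{-2mv}\chi(v)^2\big(\D Z-\eps\ip Z{\nabla v}\big),\qquad\eps=-\frac{\chi'(v)}{\chi(v)}\ge0.
\]
Proposition \ref{DivergenceInequality}, the divergence theorem and \eqref{InnerFlux} therefore give
\begin{equation}\label{Integrated}
\int\zeta e^{-2mv}\left(\frac12x^2\chi^2+\big(2\chi|\chi'|-|\chi'|^2\big)P-\frac{C_1}s\chi^2\right)\le C\,V(o,1),
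\end{equation}
where $\chi$ and $\chi'$ are evaluated at $v$. By \eqref{APriori} and dominated convergence, \eqref{Integrated} remains true if compact support is replaced by the condition $\chi(\tau)+|\chi'(\tau)|=O(e^{-\tau})$.

Given $T\ge0$, choose $\chi$ with $\chi(0)=1$ such that $\eps=C_1/s$ on $\{v<T\}$ and $\eps=1$ on $\{v>T\}$. At each point, either $P\ge1$ or $x=-\theta$. Thus
\[
\tfrac14x^2+\eps(2-\eps)P\ge\min\left\{\eps,\tfrac14\theta^2\right\},
\]
and \eqref{Integrated} implies
\begin{equation}\label{Final}
\int_{\{r>R_1\}}e^{-2mv}\chi(v)^2\left(\frac14x^2+\frac{\theta^2}8\mathbf 1_{\{v>T\}}\right)\le C\,V(o,1).
\end{equation}
In particular, the set $\{r>R_1,\ T<v\le T+1\}$ has volume at most $Ce^{2(m+C_1/s)T}V(o,1)$. On $\{R_1<r<s\}$ we have $0<v\le r+C\le s+C$ by \eqref{Bounds}. Summing over the integers $0\le T\le s+C$, and adding $V(o,R_1+1)\le CV(o,1)$, proves \eqref{VolumeBound}.

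Finally, take $T=s+C$ in \eqref{Final}. Then $e^{-2mv}\chi(v)^2\ge ce^{-2mr}$ on $\{R_1<r<s\}$, and \eqref{DefectBound} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{VolumeComparison}]
The base point and the parameter $s\ge s_0$ in \eqref{VolumeBound} are arbitrary. Using the Riemannian Bishop--Gromov inequality for radii below $s_0$, we conclude that
\begin{equation}\label{UnitScale}
V(q,R)\le Ce^{2mR}\,V\left(q,\tfrac12\right)\qquad\text{for all }q\in M,\ R\ge1.
\end{equation}

If $R\le1$, the theorem follows from the Riemannian inequality. If $R'\le1\le R$, it follows by combining that case with \eqref{UnitScale}. Suppose now that $1\le R'\le R$. Let $\{q_i\}$ be a maximal $1$-separated subset of $\{r\le R'-1\}$. The balls $B(q_i,R-R'+2)$ cover $B(o,R)$, while the balls $B(q_i,\frac12)$ are disjoint and lie in $B(o,R')$. By \eqref{UnitScale},
\[
V(o,R)\le Ce^{2m(R-R')}V(o,R')\le C\,\frac{\sinh^{2m}R}{\sinh^{2m}R'}\,V(o,R').\qedhere
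\]
\end{proof}

\section{Cheeger Constant of the Universal Cover}\label{Cheeger}

When the entropy is maximal, estimate \eqref{DefectBound} forces $x$ to be small on large regions. On such regions, $v$ can play the role that the logarithm of a Lee-eigenfunction plays in \cite{PT}.

\begin{proof}[Proof of Theorem \ref{Rigidity}]
Let $\Gamma$ be the deck group, and let $d_0$ be the diameter of $M/\Gamma$. Denote by $\mathcal N(R)$ the number of $\gamma\in\Gamma$ with $r(\gamma o)\le R$. Its exponential growth rate is $h(M,g)=2m$. Every point of $M$ lies within $d_0$ of the orbit $\Gamma o$, and so
\[
\mathcal N(R+R'+2d_0)\le\mathcal N(R+2d_0)\,\mathcal N(R'+2d_0).
\]
Fekete's lemma gives $\mathcal N(R+2d_0)\ge e^{2mR}$. It follows that
\begin{equation}\label{Poincare}
\sum_{\gamma\in\Gamma}e^{-2mr(\gamma o)}=2m\int_0^\infty e^{-2mR}\mathcal N(R)\,dR=\infty.
\end{equation}

Fix a bounded smooth domain $\Omega\subset M$. We write $v_s$ and $x_s$ to indicate the dependence on $s$. Let $\Gamma_s$ be the finite set of those $\gamma$ for which $\gamma\overline\Omega\subset\{R_1<r<s\}$. The translates of $\Omega$ have bounded overlap, so \eqref{DefectBound} gives
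\[
\sum_{\gamma\in\Gamma_s}e^{-2mr(\gamma o)}\int_{\gamma\Omega}x_s^2\le C_\Omega,
\]
with $C_\Omega$ independent of $s$. The sets $\Gamma_s$ increase to the complement of a finite subset of $\Gamma$. By \eqref{Poincare}, there are therefore $\gamma_s\in\Gamma_s$ such that $\int_{\gamma_s\Omega}x_s^2\to0$ as $s\to\infty$.

Since $|x_s|=\theta$ wherever $P<1$, equation \eqref{Equation} gives $\Delta v_s\ge2m-C|x_s|$. The divergence theorem and the gradient estimate in \eqref{Bounds} now yield
\[
2m\,V(\Omega)-C\int_{\gamma_s\Omega}|x_s|\le\int_{\gamma_s\Omega}\Delta v_s\le\left(1+\frac1s\right)A(\partial\Omega).
\]
Letting $s\to\infty$, we get $\Ch(M,g)\ge2m$. The reverse inequality holds because $\Ch(M,g)\le h(M,g)$ by the coarea formula.

By Cheeger's inequality, $\lambda_{1,2}(M)\ge m^2$. Equality holds by \cite{Munteanu1}. Munteanu's rigidity theorem \cite{Munteanu2} states that if a compact K\"ahler manifold satisfies \eqref{Ricci} and its universal cover has $\lambda_{1,2}=m^2$, then that cover is isometric to $\CH^m$. This completes the argument.
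\end{proof}

\begin{proof}[Proof of Corollary \ref{Eigenvalues}]
If $\beta>h(M,g)/p$, then $f=e^{-\beta r}$ lies in $W^{1,p}(M)$ and $|\nabla f|=\beta f$ almost everywhere. Since $M$ is complete, $f$ is a limit of test functions. Hence $\lambda_{1,p}(M)\le(h(M,g)/p)^p$. Both statements now follow from Theorems \ref{VolumeComparison} and \ref{Rigidity}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MinimalEntropy}]
Fix a K\"ahler form $\omega_0$ on $N$. Since $K_N$ is nef, the class $2\pi c_1(K_N)+\tau[\omega_0]$ is K\"ahler for every $\tau>0$. The Aubin--Yau theorem \cite{Aubin,Yau} provides a K\"ahler form $\omega_\tau$ with Ricci form
\[
\Ric(\omega_\tau)=-2(m+1)\omega_\tau+\tau\omega_0.
\]
The corresponding metric satisfies \eqref{Ricci}, so its lift to $\widetilde N$ has entropy at most $2m$. As $\tau\to0$, its volume $\frac1{m!}\int_N\omega_\tau^m$ tends to $\frac1{m!}\big(\frac\pi{m+1}\big)^m\int_Nc_1(K_N)^m$. Multiplying by $(2m)^{2m}$ gives the stated bound.
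\end{proof}

\begin{thebibliography}{99}

\bibitem{AmannCrandall} H. Amann and M. G. Crandall, \emph{On some existence theorems for semi-linear elliptic equations}, Indiana Univ. Math. J. \textbf{27} (1978), 779--790.

\bibitem{Aubin} T. Aubin, \emph{\'Equations du type Monge--Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. \textbf{102} (1978), 63--95.

\bibitem{BCG} G. Besson, G. Courtois, and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{CheegerColding} J. Cheeger and T. H. Colding, \emph{Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. \textbf{144} (1996), 189--237.

\bibitem{ChengYau} S.-Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.

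\bibitem{ChoChoi} Y.-W. L. Cho and Y.-J. Choi, \emph{Bottom of the spectrum of complete noncompact K\"ahler manifolds}, arXiv:2606.18740 (2026).

\bibitem{Evans} L. C. Evans, \emph{A second order elliptic equation with gradient constraint}, Comm. Partial Differential Equations \textbf{4} (1979), 555--572.

\bibitem{HMR} O. Hijazi, S. Montiel, and S. Raulot, \emph{The Cheeger constant of an asymptotically locally hyperbolic manifold and the Yamabe type of its conformal infinity}, Comm. Math. Phys. \textbf{374} (2020), 873--890.

\bibitem{LedrappierWang} F. Ledrappier and X. Wang, \emph{An integral formula for the volume entropy with applications to rigidity}, J. Differential Geom. \textbf{85} (2010), 461--477.

\bibitem{Lee} J. M. Lee, \emph{The spectrum of an asymptotically hyperbolic Einstein manifold}, Comm. Anal. Geom. \textbf{3} (1995), 253--271.

\bibitem{LiWang} P. Li and J. Wang, \emph{Comparison theorem for K\"ahler manifolds and positivity of spectrum}, J. Differential Geom. \textbf{69} (2005), 43--74.

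\bibitem{LiuLocal} G. Liu, \emph{Local comparison theorems for K\"ahler manifolds}, Pacific J. Math. \textbf{254} (2011), 345--360.

\bibitem{LiuShort} G. Liu, \emph{A short proof to the rigidity of volume entropy}, Math. Res. Lett. \textbf{18} (2011), 151--153.

\bibitem{LiuRicci} G. Liu, \emph{K\"ahler manifolds with Ricci curvature lower bound}, Asian J. Math. \textbf{18} (2014), 69--99.

\bibitem{Munteanu1} O. Munteanu, \emph{A sharp estimate for the bottom of the spectrum of the Laplacian on K\"ahler manifolds}, J. Differential Geom. \textbf{83} (2009), 163--187.

\bibitem{Munteanu2} O. Munteanu, \emph{On a characterization of the complex hyperbolic space}, J. Differential Geom. \textbf{84} (2010), 611--621.

\bibitem{MunteanuWang} O. Munteanu and L. Wang, \emph{Gradient estimate for harmonic functions on K\"ahler manifolds}, Trans. Amer. Math. Soc. \textbf{372} (2019), 8759--8791.

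\bibitem{PT} S. P\'erez-Ayala and A. J. Tyrrell, \emph{Holography and Cheeger constant of asymptotically CMC submanifolds}, arXiv preprint (2025).

\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\end{thebibliography}

\end{document}
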